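\documentclass[oneside,reqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\e{\varepsilon}

\begin{document}

\title{Tropical series and flat sides of the Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the single-source Abelian sandpile on the square lattice has four exactly flat sides, of length comparable to its diameter. In particular, its limit shape is not a disk. Behind each side lies a triangle with three grains at every site, except near a tropical curve with boundedly many edges. The main tool is an envelope which turns an integer superharmonic function into a tropical series. We also prove that the identity of the sandpile group of a square board has the macroscopic central square seen in experiments.
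\end{abstract}
\maketitle

\subsection{Motivation and history}
Put $n$ grains of sand at the origin of $\ZZ^2$. A site with at least four grains {\it topples}, giving one grain to each neighbor, and this continues as long as possible \cite{BTW,Dhar}. The resulting pictures, see \cite{LKG,Ostojic}, show a roughly round pile which is flattened where it meets the coordinate axes. For several related growth models the limit shape is a disk, see the survey \cite{LP2}. For the sandpile, to the best of our knowledge, it was an open problem even to rule out the disk.

We solve this problem in a strong form. {\it If $x=R$ is the rightmost column where a toppling occurs, then all the sites $(R,y)$ with $|y|\leq cR$ topple}, where $c>0$ does not depend on $n$. The same is true if every site initially has $h\leq 2$ additional grains. See Theorem~\ref{th_main}.

Here is what was known. The pile lies between a diamond and a square \cite{LR}, and between two disks of comparable radii \cite{LP1}. For the special background $h=2$ the toppled set is a square, and for $h\to-\infty$ the shape tends to a disk \cite{FR,LP1,FLP}. Pegden and Smart \cite{PS1} proved that the scaling limit exists, and Aleksanyan and Shahgholian \cite{AS} showed that its boundary is Lipschitz. Levine, Pegden and Smart \cite{LPS1,LPS2} described the equation for the limit in terms of an Apollonian packing. By \cite{PS2}, periodic patterns appear in regions where the limit of the toppling functions is a suitable quadratic polynomial. We know of no earlier proof that the single-source pile has such a region; Theorem~\ref{th_main} provides four of them.

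Another well-known picture is the identity of the sandpile group of an $m\times m$ board \cite{Creutz,DRSV,Holroyd}. In its middle one sees a large square with two grains at each site, crossed by two thin lines when $m$ is odd. Le Borgne and Rossin \cite{LR} proved that a sufficiently elongated rectangle has a central band of this kind, and certain ellipses are treated in \cite{Melchionna}. As far as we know, the case of the square remained open. In Theorem~\ref{th_identity} we prove that {\it the central square exists and has side at least $m/10-O(1)$}.

Our starting point is the paper \cite{KS} by Kalinin and Shkolnikov. There a relaxation is represented by a minimal tropical series, and minimality is tested by moving one monomial at a time, which is what their wave operators do. That theory was made for small perturbations of the state with three grains everywhere, see \cite{CPS,KS2} and the recent \cite{KLSS}. The single-source pile is very far from such a state. We show that near its four extreme points it is nevertheless governed by a tropical series.

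\subsection{Plan of this paper, main objects.}
Section~\ref{sec_toppling} collects the facts about the toppling function that we need. In Section~\ref{sec_parabola} we subtract a parabola from it and obtain an integer superharmonic function $g$. Testing minimality against one monomial, we find that $g$ is positive on the axis of the pile. If $g$ were concave, this would give a flat side at once, and the rest of the proof supplies the missing concavity.

The main object is the {\it tropical envelope} of an integer superharmonic function, see Section~\ref{sec_envelope}. It is concave, and Section~\ref{sec_approx} shows that it approximates the function with a quadratically small error. In Section~\ref{sec_sector} we find a scale where this approximation applies to $g$, and in Section~\ref{sec_linear} we iterate it. Section~\ref{sec_column} gives the exact flatness.

Section~\ref{sec_identity} is about the identity. It uses the same comparison with parabolas but not the envelope, and can be read independently. The results on the single-source pile are put together in Section~\ref{sec_summary}. We do not determine the exact size of the flat sides or of the central square.

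\subsection{Acknowledgments}
Besides the point of view of \cite{KS}, we borrow from there the bound for the slopes of a bounded tropical series. The least action principle and its use with one-dimensional parabolas come from \cite{FLP}. Monotonicity by reflection appears in \cite{AS}. Our envelope is the usual inf-convolution, see \cite{LL}. The observation that small integer second differences must vanish is used for harmonic functions in \cite{KS3}. Section~\ref{sec_sector} is a Phragm\'en--Lindel\"of argument.

\section{The toppling function}
\label{sec_toppling}

Points of the lattice are called {\it sites}. We write $z'\sim z$ for neighboring sites and put
$$\Delta f(z)=\sum_{z'\sim z}\big(f(z')-f(z)\big).$$
A function is {\it superharmonic} if $\Delta f\leq 0$. For a set $A$ of sites, $\partial A$ is the set of sites outside $A$ which have a neighbor in $A$. The Euclidean norm is denoted by $|\cdot|$.

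Fix an integer $h\leq 2$, possibly negative, and let $k=3-h\geq 1$. The classical case is $h=0$. The state $h+n\delta_0$ relaxes after finitely many topplings \cite{FR,FLP}. Let $v(z)$ be the number of topplings at $z$. The final state is
$$s_n=h+n\delta_0+\Delta v\leq 3.$$
The {\it least action principle} \cite{FLP} says that $v$ is the pointwise minimum of all functions $v':\ZZ^2\to\ZZ_{\geq 0}$ such that
\begin{equation}
\label{eq_least}
n\delta_0+\Delta v'\leq k.
\end{equation}
In particular, $v$ is invariant under the eight symmetries of the square.

\begin{remark}
\label{rem_laplacian}
Away from the origin we have $-2\leq\Delta v\leq k$. Indeed, if $v(z)>0$ then $s_n(z)\geq 0$, and if $v(z)=0$ then $\Delta v(z)\geq 0$.
\end{remark}

\begin{lemma}[cf. \cite{AS}]
\label{lem_monotone}
The function $v(x,y)$ is non-increasing in $|x|$ and in $|y|$.
\end{lemma}

\begin{proof}
Fix an integer $j\geq 0$ and let $\sigma$ be the reflection in the line $y=j+\frac12$. Put $v'=v$ for $y\leq j$ and $v'=\min(v,v\circ\sigma)$ for $y>j$. At a site where $v'=v$ we have $\Delta v'\leq\Delta v$.

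Suppose that $v'(z)=v(\sigma z)<v(z)$. Then $z$ is not the origin, and $v'\leq v\circ\sigma$ at all neighbors of $z$. This is clear for the neighbors above the line. A neighbor below the line can only be $\sigma z$, where the inequality reads $v(\sigma z)\leq v(z)$. Therefore $\Delta v'(z)\leq\Delta v(\sigma z)\leq k$.

So $v'$ satisfies \eqref{eq_least}, whence $v\leq v'$ and $v(x,j+1)\leq v(x,j)$. The rest follows by symmetry.
\end{proof}

\begin{definition}
The {\it radius} $R=R_n$ of the pile is the largest $x$ with $v(x,0)>0$.
\end{definition}

By Lemma~\ref{lem_monotone} all toppled sites lie in $[-R,R]^2$. The function $s_n-h$ has sum $n$, is at most $k$, and vanishes outside $[-R-1,R+1]^2$. Hence
\begin{equation}
\label{eq_radius}
n\leq k(2R+3)^2,
\end{equation}
and $R\to\infty$ as $n\to\infty$.

\section{Subtracting a parabola}
\label{sec_parabola}

In Sections~\ref{sec_parabola}--\ref{sec_column} we use the coordinates $(t,y)$, where $t=R+1-x$. In these coordinates $v=0$ for $t\leq 0$, $v(1,0)\geq 1$, and the source is at $(R+1,0)$.

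\begin{definition}
\label{def_g}
Put $g(t,y)=v(t,y)-Q(t)$, where
$$Q(t)=\frac{k\,t(t-1)}{2}\ \text{ for } t\geq 0,\qquad Q(t)=-kt\ \text{ for } t\leq 0.$$
\end{definition}

We have $\Delta Q=k$ for $t\geq 0$ and $\Delta Q=\Delta v=0$ for $t<0$. Thus $g$ is an {\bf integer superharmonic} function on $\ZZ^2$, and
\begin{equation}
\label{eq_g}
g=kt\ \text{ for } t\leq 0,\qquad g\geq-\frac k2t^2\ \text{ for } t\geq 0.
\end{equation}
Away from the source $\Delta g\geq-(k+2)$ by Remark~\ref{rem_laplacian}. At the sites with $t\geq 0$ other than the source we have $s_n=3+\Delta g$.

Following \cite{KS}, a {\it monomial} is a function $\ell(t,y)=it+jy+a$ with $i,j\in\ZZ$ and $a\in\RR$. Its {\it slope} is $\nabla\ell=(i,j)$. A {\it tropical polynomial} $F$ is the minimum of finitely many monomials, and a {\it tropical series} is a function which is locally of this form. The {\it tropical curve} $C(F)$ is the set where $F$ is not smooth.

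The next lemma says that $g$ cannot be lowered by inserting a monomial.

\begin{lemma}
\label{lem_monomial}
Let $A$ be a set of sites with $0\leq t\leq R$. Let $\ell$ be a monomial with integer constant term such that $Q+\ell\geq 0$ on $A$. If $g\leq\ell$ on $\partial A$, then $g\leq\ell$ on $A$.
\end{lemma}

\begin{proof}
Let $v'=\min(v,Q+\ell)$ on $A$ and $v'=v$ elsewhere. Then $0\leq v'\leq v$, and $v'\leq Q+\ell$ on $A\cup\partial A$. Where $v'=v$ we have $\Delta v'\leq\Delta v$. All other sites lie in $A$, and there $\Delta v'\leq\Delta(Q+\ell)=k$. Since the source is not in $A$, the least action principle gives $v\leq v'$.
\end{proof}

\begin{corollary}
\label{cor_axis}
We have $g(t,0)\geq 1$ for $t=1,\dots,R+1$.
\end{corollary}

\begin{proof}
We know that $g(1,0)=v(1,0)\geq 1$. Suppose that $g(T,0)\leq 0$, where $2\leq T\leq R+1$. By Lemma~\ref{lem_monotone}, $g\leq 0$ on the whole column $t=T$. Also, $g=0$ on the column $t=0$. Lemma~\ref{lem_monomial} with $\ell=0$ and $A=\{0<t<T\}$ gives $g(1,0)\leq 0$, a contradiction.
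\end{proof}

We will work in the following diamonds and triangles, see Figure~\ref{fig_diamond}:
$$D_\rho=\{(t,y)\in\RR^2 : |t|+|y|\leq\rho\},\qquad \Theta_\rho=D_\rho\cap\{t\geq 0\}.$$

\begin{remark}
\label{rem_vertices}
Let $\rho\leq R$ be a positive integer. By \eqref{eq_g} and Corollary~\ref{cor_axis}, $g\geq 0$ at the three vertices of $\Theta_\rho$, and $g\geq-k\rho$ at the four vertices of $D_\rho$.
\end{remark}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.9]
\fill[gray!20] (0,2)--(2,0)--(0,-2)--cycle;
\draw (-2,0)--(0,2)--(2,0)--(0,-2)--cycle;
\draw[dashed] (0,-2.3)--(0,2.3) node[above]{$t=0$};
\draw[very thick] (0,0)--(5,0);
\fill (5,0) circle (2pt);
\draw (5,0) node[right]{source};
\draw (3.4,0) node[above]{$g\geq 1$};
\draw (-0.9,0) node{$g=kt$};
\draw (0.6,0.6) node{$\Theta_\rho$};
\end{tikzpicture}
\caption{The diamond $D_\rho$ at the extreme point of the pile. All topplings happen to the right of the dashed line.}
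\label{fig_diamond}
\end{figure}

\section{Tropical envelope}
\label{sec_envelope}

In this section and the next one, $f:\ZZ^2\to\ZZ$ is any superharmonic function. We extend $f$ to $\RR^2$ by bilinear interpolation in each unit square, and later do the same for $g$. We fix $M=1000$.

\begin{definition}
\label{def_envelope}
The {\it tropical envelope} of $f$ over a compact set $D\subset\RR^2$ is the continuous function
$$F(p)=\min_{z\in D}\Big(f(z)+\frac{|z-p|^2}{2M}\Big).$$
A point $z$ where the minimum is attained is a {\it foot} of $p$. A foot is {\it deep} if the disk of radius $6$ around it lies in $D$.
\end{definition}

Note that $F\leq f$ on $D$, and $F\geq\min_Df$ everywhere.

\begin{example}
If $f=\min(0,t)$ and $D$ is a large disk, then $F=\min(0,t-M/2)$ away from the boundary of $D$.
\end{example}

\begin{lemma}
\label{lem_foot}
Let $z$ be a deep foot of $p$. Then $f$ coincides on the square $z+[-1,1]^2$ with a monomial of slope $(p-z)/M$. In particular, this vector is integer.
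\end{lemma}

\begin{proof}
The paraboloid $q(\zeta)=F(p)-|\zeta-p|^2/(2M)$ satisfies $q\leq f$ on $D$ and $q(z)=f(z)$. Consider $\varphi=f-q$ on sites. It is non-negative in $D$, and $\Delta\varphi\leq 2/M$.

The bilinear interpolation of $q$ differs from $q$ by at most $1/(4M)$. So the bilinear interpolation of $\varphi$ is at most $1/(4M)$ at $z$. Hence a unit square containing $z$ has a corner $z_1$ with
\begin{equation}
\label{eq_corner}
\varphi(z_1)\leq\frac1{4M}.
\end{equation}
All sites within four steps of $z_1$ lie in $D$. If $\zeta$ is within three steps of $z_1$ and $\zeta'\sim\zeta$, then $\varphi(\zeta')\leq 4\varphi(\zeta)+2/M$, because $\varphi\geq 0$ at the other neighbors of $\zeta$. So each step multiplies $\varphi+1/M$ by at most $4$. We obtain $0\leq\varphi\leq 320/M$ at the sites of the block $z_1+[-2,2]^2$.

Therefore all second differences of $f=\varphi+q$ in this block, pure and mixed, are at most $641/M<1$ in absolute value. They are integers, so they vanish, and $f$ is a monomial on the block. The block contains $z+[-1,1]^2$. Finally, $f-q$ has a local minimum at $z$, so $\nabla f(z)=\nabla q(z)=(p-z)/M$.
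\end{proof}

Thus a deep foot $z$ of $p$ defines a monomial
\begin{equation}
\label{eq_support}
\ell_p(p')=F(p)+\frac{p-z}{M}\cdot(p'-p).
\end{equation}
If $p$ has several deep feet, we choose any of them. Taking $z+p'-p$ as a competitor in the definition of $F(p')$, we see from Lemma~\ref{lem_foot} that
\begin{equation}
\label{eq_local}
F\leq\ell_p\ \text{ near } p,\qquad F(p)=\ell_p(p).
\end{equation}

\begin{lemma}
\label{lem_concave}
If every interior point of a segment has a deep foot, then $F$ is concave on this segment.
\end{lemma}

\begin{proof}
Suppose not. Pass to a smaller segment and subtract an affine function so that the result vanishes at both ends and has a negative minimum. Let $p$ be the last point where this minimum is attained. By \eqref{eq_local} our function has an affine majorant near $p$ which agrees with it at $p$. This majorant has a local minimum at $p$, so it is constant along the segment. Then the minimum is attained at all points close to $p$, which contradicts the choice of $p$.
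\end{proof}

\begin{theorem}
\label{th_envelope}
Let $U$ be a bounded convex open set all of whose points have deep feet. Then $F$ is a tropical polynomial on $U$. More precisely, $F=\min_{p\in U}\ell_p$ on $U$, and only finitely many of the monomials $\ell_p$ are distinct.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_concave}, $F$ is concave on $U$. So the inequality in \eqref{eq_local} holds on all of $U$, and $F=\min_p\ell_p$. Two of these monomials with the same slope coincide, since both lie above $F$ and touch it. The slopes are integer and bounded, because $U$ and $D$ are bounded.
\end{proof}

\begin{remark}
Integrality is essential: the envelope of the harmonic function $\e ty$, with $\e>0$ small, is a saddle. In the scaling limit Theorem~\ref{th_envelope} corresponds to the cones over the largest circles in the description \cite{LPS2} of integer superharmonic matrices. We do not use that description.
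\end{remark}

\section{Approximation by tropical polynomials}
\label{sec_approx}

\begin{lemma}
\label{lem_harnack}
There is an absolute constant $C$ with the following property. Let $s$ be a positive integer, $z_1$ a site, and $B$ the set of sites at distance less than $2s$ from $z_1$. If $\varphi\geq 0$ on $B\cup\partial B$ and $|\Delta\varphi|\leq K$ on $B$, then
$$\varphi(p)\leq C\big(\varphi(z_1)+Ks^2\big)\quad\text{for all sites $p$ with } |p-z_1|\leq s.$$
\end{lemma}

\begin{proof}
Let $H\geq 0$ be the function which is harmonic on $B$ and equal to $\varphi$ on $\partial B$. Comparison with $\frac K4\big((2s+1)^2-|\zeta-z_1|^2\big)$ gives $|\varphi-H|\leq K(2s+1)^2/4$. The discrete Harnack inequality \cite[Theorem 1.7.2]{Lawler} states that $H(p)\leq C'H(z_1)$ for $|p-z_1|\leq s$, with an absolute constant $C'$. The lemma follows.
\end{proof}

\begin{proposition}
\label{prop_approx}
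For each $K\geq 1$ there are positive constants $\e_*,\delta_*,C_0$ such that the following holds. Let $f$ be an integer superharmonic function with $f\leq 0$ for $t\leq 0$. Suppose that $\Delta f\geq-K$ at the sites of $D_\rho$ and $f\geq-E$ on $D_\rho$, where
$$0\leq E\leq\e_*\delta^2,\qquad \delta_*\leq\delta<\rho.$$
Let $F$ be the tropical envelope of $f$ over $D_\rho$. Then
\begin{enumerate}[a)]
\item all feet of the points of $D_{\rho-\delta}$ are deep, and $F$ is a tropical polynomial on $D_{\rho-\delta}$, equal to the minimum of $\ell_p$ over $p\in D_{\rho-\delta}$;
\item $|\nabla\ell_p|\leq 6E/\delta$ for $p\in D_{\rho-\delta}$;
\item $f\leq F+C_0(1+E/\delta)^2$ at the sites of $D_{\rho-\delta}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be the interior of $D_{\rho-\delta/2}$. A disk of radius $\delta/3$ lies in $U$ if its center is in $D_{\rho-\delta}$, and lies in $D_\rho$ if its center is in $U$. We have $F\geq-E$ everywhere and $F\leq f\leq 0$ on $U\cap\{t\leq 0\}$.

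Let $p\in U$ and $F(p)\leq E+1$. Any foot $z$ of $p$ satisfies $|z-p|^2\leq 2M(2E+1)$. If $\e_*$ is small and $\delta_*$ is large, this gives $|z-p|+6\leq\delta/3$, so $z$ is deep.

We claim that $F<E+1$ on $U$. Otherwise, moving along a ray from the origin, we meet a first point $p\in U$ with $F(p)=E+1$. This ray goes into $\{t>0\}$, so $F\leq 0$ on $[-p,0]$. Thus $F\leq E+1$ on $[-p,p]$, and $F$ is concave there by Lemma~\ref{lem_concave}. Therefore
\begin{equation}
\label{eq_reflect}
F(p)\leq 2F(0)-F(-p)\leq E,
\end{equation}
a contradiction. So Theorem~\ref{th_envelope} applies to $U$, and a) follows.

Now \eqref{eq_reflect} holds for all $p\in U$, hence $|F|\leq E$ on $U$. Let $p\in D_{\rho-\delta}$. Then $\ell_p(p)\leq E$, and $\ell_p\geq F\geq-E$ on the disk of radius $\delta/3$ around $p$. This gives b).

Let $p$ be a site of $D_{\rho-\delta}$, and let $z$ be the foot defining $\ell_p$. By b), $|z-p|\leq 6ME/\delta$. Take $\varphi$ and $z_1$ from the proof of Lemma~\ref{lem_foot}. At the sites of $D_\rho$ we have $\varphi\geq 0$ and $|\Delta\varphi|\leq K$, and
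$$\varphi(p)=f(p)-F(p),\qquad |p-z_1|\leq s:=\lceil 6ME/\delta\rceil+2.$$
If $\e_*$ is small and $\delta_*$ is large, then $3s+1\leq\delta/3$, so the set $B\cup\partial B$ from Lemma~\ref{lem_harnack} lies in $D_\rho$. That lemma and \eqref{eq_corner} give c).
\end{proof}

\section{An estimate in a sector}
\label{sec_sector}

We return to the function $g$ of Definition~\ref{def_g}. Proposition~\ref{prop_approx} requires a quadratic lower bound with a small constant, and the constant in \eqref{eq_g} is not small. However, \eqref{eq_g} is good enough near the line $t=0$, and Corollary~\ref{cor_axis} takes care of the axis. What remains is a sector of angle less than $\pi/2$. In such a sector the influence of distant boundary values decays faster than quadratically towards the vertex.

\begin{lemma}
\label{lem_sector}
For each $\e>0$ there are $c_0\in(0,\frac12]$ and $r_1$, depending only on $\e$ and $k$, such that $g\geq-\e r^2$ on $D_r$ whenever $r_1\leq r\leq c_0R$.
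\end{lemma}

\begin{proof}
Choose $\eta>0$ with $2k\eta\leq\e/3$. Let $\theta$ be the polar angle, measured from the positive $t$-axis. The sector $\Sigma=\{y>0,\ t>\eta y\}$ is given by $0<\theta<2\theta_0$ with $\theta_0<\pi/4$. Choose $2<\alpha<\beta<\pi/(2\theta_0)$ and put
$$\psi(z)=|z|^\alpha\cos\big(\beta(\theta-\theta_0)\big).$$
On a slightly larger sector the cosine is at least some $\kappa>0$. By Taylor's formula, at distant sites of $\Sigma$ we have
$$\Delta\psi(z)=(\alpha^2-\beta^2)|z|^{\alpha-2}\cos\big(\beta(\theta-\theta_0)\big)+O(|z|^{\alpha-4}).$$
So there is $r_0\geq 2$ such that for each site $z\in\Sigma$ with $|z|\geq r_0$ we have $\Delta\psi(z)\leq 0$, and $\psi(z')\geq\kappa|z'|^\alpha$ for $z'=z$ and for all $z'\sim z$.

Let $A$ be the set of sites $z\in\Sigma$ with $r_0\leq|z|\leq R$. Since $ty$ is harmonic, the function
$$b(z)=\frac k2\big(\eta\,ty+\kappa^{-1}R^{2-\alpha}\psi(z)+r_0^2\big)$$
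is superharmonic on $A$. Let us check that $g+b\geq 0$ at each $z=(t,y)\in\partial A$. Such a site has $t,y\geq 0$ and $|z|\leq R+1$, and all three terms of $b(z)$ are non-negative. If $y=0$, then $g(z)\geq 0$ by Corollary~\ref{cor_axis} and \eqref{eq_g}. Otherwise we use $g\geq-\frac k2t^2$ and one of the following:
\begin{itemize}
\item $t\leq\eta y$, and then $t^2\leq\eta\,ty$;
\item $|z|>R$, and then $t^2\leq R^{2-\alpha}|z|^\alpha\leq\kappa^{-1}R^{2-\alpha}\psi(z)$;
\item $|z|<r_0$, and then $t^2\leq r_0^2$.
\end{itemize}
By the minimum principle, $g+b\geq 0$ on $A$. It follows that
$$-g(z)\leq\frac k2\big(\eta|z|^2+\kappa^{-1}R^{2-\alpha}|z|^\alpha+r_0^2\big)+k|z|$$
for all sites with $|z|\leq R$. Indeed, the sites of the quadrant $t,y\geq 0$ outside $A$ are covered by the cases just listed, $g$ is even in $y$, and $g=kt$ for $t\leq 0$.

For $r\geq 2$ the values of $g$ on $D_r$ are averages of its values at sites with $|z|\leq 2r$. So for $2\leq r\leq c_0R$ we have on $D_r$
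$$-g\leq\Big(2k\eta+\frac{2^\alpha k}{2\kappa}\,c_0^{\alpha-2}\Big)r^2+\frac k2r_0^2+2kr.$$
This is at most $\e r^2$ if $c_0$ is small and $r$ is large.
\end{proof}

\section{How to pass from a quadratic bound to a linear one}
\label{sec_linear}

We apply Proposition~\ref{prop_approx} to $f=g$ with $K=k+2$. The diamonds below do not contain the source. Put $\e=\min\big(\e_*,1/(16C_0)\big)$, and take $c_0$ from Lemma~\ref{lem_sector} applied to $\e/16$. Let $r$ be the power of two with $c_0R/2<r\leq c_0R$. From now on $n$, and hence $r$, is large in terms of $k$.

\begin{lemma}
\label{lem_linear}
We have $g\geq-9kr$ on $D_{r/2}$.
\end{lemma}

\begin{proof}
Put $\delta_j=2^{-j-2}r$, $\rho_0=r$ and $\rho_{j+1}=\rho_j-\delta_j$, so that $\rho_j>r/2$. Let $J$ be the first index with
$$\e\delta_J^2<8(kr+2C_0).$$
Since $r$ is large, for $j<J$ the number $\delta_j$ is an integer greater than $\delta_*$. We prove by induction on $j\leq J$ that
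\begin{equation}
\label{eq_induction}
g\geq-\e\delta_j^2\quad\text{on } D_{\rho_j}.
\end{equation}
For $j=0$ this is Lemma~\ref{lem_sector}.

Suppose that \eqref{eq_induction} holds for some $j<J$. Let $F$ be the tropical envelope of $g$ over $D_{\rho_j}$, and use Proposition~\ref{prop_approx} with $\delta=\delta_j$, $E=\e\delta_j^2$. By its part c) and Remark~\ref{rem_vertices}, at the four vertices of $D_{\rho_{j+1}}$ we have
$$-F\leq kr+C_0(1+\e\delta_j)^2\leq(kr+2C_0)+2C_0\e^2\delta_j^2\leq\frac{\e\delta_j^2}8+\frac{\e\delta_j^2}8=\e\delta_{j+1}^2.$$
As $F$ is concave, the same bound holds on all of $D_{\rho_{j+1}}$. Since $g\geq F$, we obtain \eqref{eq_induction} for $j+1$.

For $j=J$ we get $g\geq-8(kr+2C_0)\geq-9kr$ on $D_{r/2}$.
\end{proof}

Put $L=r/4$. From now on $F$ denotes the tropical envelope of $g$ over $D_{2L}$.

\begin{proposition}
\label{prop_polynomial}
There is $C_1$, depending only on $k$, such that
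\begin{enumerate}[a)]\item $F$ is a tropical polynomial on $D_L$, and $|\nabla\ell_p|\leq 216k$ for $p\in D_L$;
\item $F\leq g\leq F+C_1$ at the sites of $D_L$;
\item $F\geq-C_1$ on $\Theta_L$;
\item $s_n(z)=3$ at every site $z\in\Theta_{L/2}$ whose distance to $C(F)$ exceeds $216kM$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a) and b) apply Proposition~\ref{prop_approx} with $\rho=2L$, $\delta=L$ and $E=36kL$, which is possible by Lemma~\ref{lem_linear}. Part c) follows from b), Remark~\ref{rem_vertices} and concavity.

In d), $F$ equals a single monomial $\ell$ on a neighborhood of the closed disk of radius $216kM$ around $z$. This disk lies in $D_L$ and contains $p=z+M\nabla\ell$. Since $F$ is smooth at $p$, we have $\ell_p=\ell$. By \eqref{eq_support}, $z$ is a deep foot of $p$. Lemma~\ref{lem_foot} gives $\Delta g(z)=0$, that is, $s_n(z)=3$.
\end{proof}

\section{The last column}
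\label{sec_column}

By Proposition~\ref{prop_polynomial}, $v\geq Q-C_1$ at the sites of $\Theta_L$. So the boundary of the pile stays within bounded distance of a vertical segment of length about $2L$. To get rid of this bounded error we use twice the following observation.

\begin{remark}
\label{rem_zero}
Suppose that $-C_1\leq F\leq 0$ on a closed disk in $D_L$ with center $p$ and radius greater than $C_1$. Then $\ell_p(p)\leq 0$ and $\ell_p\geq-C_1$ on the disk, so $|\nabla\ell_p|<1$ and therefore $\nabla\ell_p=0$. Consequently $F\leq F(p)$ on all of $D_L$. Also, $p$ is its own foot by \eqref{eq_support}, so $g(p)=F(p)$.
\end{remark}

\begin{proposition}
\label{prop_column}
We have $v(1,y)\geq 1$ for all integers $y$ with $|y|\leq L/4$.
\end{proposition}

\begin{proof}
Suppose the contrary. By Lemma~\ref{lem_monotone}, $g(1,y)=v(1,y)=0$ for $y\geq L/4$. Fix an integer $T>2C_1$, independent of $n$.

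The rectangle $[0,T]\times[L/4,L/2]$ lies in $\Theta_L$. Since $F(0,y)\leq 0$, Proposition~\ref{prop_polynomial} gives
$$-C_1\leq g\leq 216kT+C_1$$
at its sites. In each of its $T+1$ columns $g$ is integer and non-increasing in $y$. So the total number of jumps in these columns is bounded independently of $n$. As $L$ is large, there is an integer $y_1$ such that each of $g(0,y),\dots,g(T,y)$ is constant for $y$ in an interval $[y_1-1,y_1+T+1]\subset[L/4,L/2]$.

In the square $S=[0,T]\times[y_1,y_1+T]$ the inequality $\Delta g\leq 0$ now means that $g$ is concave in $t$. As $g$ vanishes there for $t=0$ and $t=1$, we get $g\leq 0$ on $S$. Hence $-C_1\leq F\leq 0$ on $S$. Remark~\ref{rem_zero}, applied at the center of $S$, shows that $F\leq 0$ on $D_L$.

Thus $-C_1\leq F\leq 0$ on the whole triangle $\Theta_L$. Remark~\ref{rem_zero}, applied at $p=(L/2,0)$, gives $g(p)=F(p)\leq 0$. This contradicts Corollary~\ref{cor_axis}.
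\end{proof}

\begin{question}
Does the single-source pile in $\ZZ^d$, $d\geq 3$, have flat facets? Our proof of Lemma~\ref{lem_sector} uses the fact that the axis separates a half-plane.
\end{question}

\section{The central square of the identity}
\label{sec_identity}

Let $N=(m+1)/2$. In this section the sites are the points $(x,y)$ with $x,y\in N+\ZZ$, and $S_a$ is the set of sites with $\max(|x|,|y|)\leq a$. The $m\times m$ {\it board} is $S_{N-1}$; sand which leaves it is lost. Let $o$ be the central site $(0,0)$ for odd $m$, and $(\frac12,\frac12)$ for even $m$. We write $\deg_Az$ for the number of neighbors of $z$ in a set $A$.

By Dhar's criterion \cite{Dhar,Holroyd}, a state $e:S_{N-1}\to\{0,1,2,3\}$ is recurrent if and only if
\begin{equation}
\label{eq_dhar}
\text{every non-empty } A\subset S_{N-1}\text{ contains a site $z$ with } e(z)\geq\deg_Az.
\end{equation}
The {\it identity} is the unique recurrent state of the form $e=\Delta u$, where $u$ is an integer function vanishing outside the board. By uniqueness, $e$ and $u$ have all the symmetries of the square.

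\begin{theorem}
\label{th_identity}
Let $(x,y)$ be a site with $\max(|x|,|y|)\leq m/20-5$. Then $e(x,y)$ is the number of non-zero coordinates of $(x,y)$. In other words, on this square $e=2$, except that for odd $m$ we have $e=0$ at the center and $e=1$ on the rest of the two axes.
\end{theorem}

We may assume that $m\geq 100$. As in Section~\ref{sec_parabola}, we start by subtracting parabolas.

\begin{definition}
Let $\omega(x)=\binom{\lceil|x|\rceil}{2}$ and $u_0(x,y)=\omega(x)+\omega(y)$. Put $w=u-u(o)-u_0$.
\end{definition}

The second difference of $\omega$ is $1$ at $x\neq 0$ and $0$ at $x=0$. So $\Delta u_0$ is the number of non-zero coordinates. The function $w$ is integer and symmetric, $w(o)=0$, and $e=\Delta u_0+\Delta w$. We will show that $w$ vanishes on a large square.

\begin{lemma}
\label{lem_compare}
Let $A\subset S_{N-1}$, and let $b$ be an integer function with $\Delta b\leq 1$ on $A$. If $w\leq b$ on $\partial A$, then $w\leq b$ on $A$.
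\end{lemma}

\begin{proof}
Otherwise let $A'\subset A$ be the set where $w-b$ attains its positive maximum over $A$. For $z\in A'$ we have $\Delta(w-b)(z)\leq\deg_{A'}z-4$. Hence $e(z)\leq 2+1+\deg_{A'}z-4<\deg_{A'}z$, contrary to \eqref{eq_dhar}.
\end{proof}

\begin{lemma}
\label{lem_path}
There is a lattice path in $S_N$ from $o$ to $\partial S_{N-1}$ along which $w\leq 0$.
\end{lemma}

\begin{proof}
Let $A$ be the connected component of $o$ in $S_{N-1}\cap\{w\leq 0\}$. It is symmetric. If there is no such path, then $w>0$ on $\partial A$. Let $A'\subset A$ be the symmetric set where $w$ attains its minimum over $A$. For $z\in A'$ we have
$$e(z)\geq\Delta u_0(z)+4-\deg_{A'}z.$$
If $A'$ has sites with $x,y>0$, let $z$ be one of them with the largest $x+y$. Then $\Delta u_0(z)=2$ and $\deg_{A'}z\leq 2$. Otherwise $A'$ lies on the axes, and we take $z=(x,0)\in A'$ with the largest $x$. If $x>0$, then $\Delta u_0(z)=1$ and $\deg_{A'}z\leq 1$. If $x=0$, then $\deg_{A'}z=0$. In each case $e(z)\geq 4$, which is impossible.
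\end{proof}

\begin{lemma}
\label{lem_diagonal}
We have $w\leq 0$ on the diagonals of the board.
\end{lemma}

\begin{proof}
Suppose that $w(z)>0$ for $z=(x,x)$ with $0<x<N$. Apply Lemma~\ref{lem_compare} with $b=0$ to the component of $z$ in $S_{N-1}\cap\{w>0\}$. We find a path $\gamma_+$ in $S_N$ from $z$ to $\partial S_{N-1}$ along which $w>0$. Let $\gamma_-$ be the path from Lemma~\ref{lem_path}.

The folding $(x,y)\mapsto\big(\max(|x|,|y|),\min(|x|,|y|)\big)$ preserves $w$ and takes neighboring sites to neighboring or equal sites. So we may assume that both paths lie in the triangle $0\leq y\leq x\leq N$. Let $(N,y_\pm)$ be the endpoint of $\gamma_\pm$. The function
\begin{equation}
\label{eq_side}
w(N,y)=-u(o)-\omega(N)-\omega(y)
\end{equation}
is non-increasing for $y\geq 0$, hence $y_+<y_-$. Thus the points $(N,y_+)$, $(N,y_-)$, $z$, $o$ lie on the boundary of the triangle in this cyclic order. Therefore $\gamma_+$ and $\gamma_-$ intersect. Being lattice paths, they have a common site, where both $w>0$ and $w\leq 0$. This is a contradiction.
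\end{proof}

Put $a=N-\lceil 2N/\sqrt5\,\rceil-1$. Since $1-2/\sqrt5>1/10$, we have $a>m/20-2$.

\begin{lemma}
\label{lem_square}
We have $w\leq 0$ on $S_a$.
\end{lemma}

\begin{proof}
First we estimate $u(o)$. Consider
$$P(x,y)=\frac34\Big(x^2+y^2+\frac{x^4-6x^2y^2+y^4}{5N^2}-\frac65N^2\Big).$$
A direct calculation gives $\Delta P=3+\frac3{5N^2}\geq\Delta u$ on the board. Also, $P$ is symmetric, and $P(N,y)=\frac3{20}y^2\big(\frac{y^2}{N^2}-1\big)\leq 0$ for $|y|\leq N$. By the maximum principle, $u(o)\geq P(o)\geq-\frac9{10}N^2$. Since $\omega(N)\geq N(N-1)/2$, formula \eqref{eq_side} gives
$$w(N,y)\leq\frac25N^2+\frac N2.$$

Let $b(x,y)=\binom{x-a+1}{2}$ for $x\geq a$, and $b=0$ for $x\leq a$. Then $b\geq 0$, $\Delta b\leq 1$, and
$$b(N,y)\geq\frac12\Big(\frac{2N}{\sqrt5}+1\Big)^2\geq w(N,y).$$
Let $A$ be the set of sites with $|y|<x<N$. The sites of $\partial A$ lie on the diagonals of the board or on the line $x=N$. So $w\leq b$ on $\partial A$ by Lemma~\ref{lem_diagonal}, and $w\leq b$ on $A$ by Lemma~\ref{lem_compare}. In particular, $w\leq 0$ for $|y|\leq x\leq a$. The lemma follows by symmetry.
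\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_identity}]
Let $Z$ be the set of zeros of $w$ in $S_a$. By Lemma~\ref{lem_square},
\begin{equation}
\label{eq_zero}
e(z)\leq\Delta u_0(z)-4+\deg_Zz\qquad\text{for } z\in Z\cap S_{a-1}.
\end{equation}
By a {\it strip} we mean either a pair of adjacent columns within $|x|\leq a-1$ or, for odd $m$, the single column $x=0$. Call the rows with $|y|\leq\frac12$ and the columns with $|x|\leq\frac12$ {\it central}.

We claim that a strip which meets $Z$ in a central row meets $Z$ in every row of $S_a$. Suppose not. By symmetry the strip misses $Z$ in two non-central rows $y=\pm y_0$, where $0<y_0\leq a$. Let $A$ be the non-empty set of sites of $Z$ in the strip with $|y|<y_0$, and let $z\in A$. For a pair of columns we have $\Delta u_0(z)\leq 2$ and $\deg_Zz\leq\deg_Az+1$. For the single column we have $\Delta u_0(z)\leq 1$ and $\deg_Zz\leq\deg_Az+2$. In both cases \eqref{eq_zero} gives $e(z)<\deg_Az$ for all $z\in A$, contrary to \eqref{eq_dhar}.

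The central columns form a strip containing $o\in Z$. By the claim and symmetry, $Z$ contains the central columns of $S_a$, and hence also its central rows. Now the claim applies to every strip. Using symmetry again, we see that of any two neighboring sites of $S_{a-1}$ at least one lies in $Z$.

A site $z\in S_{a-2}\setminus Z$ would therefore have $w(z)\leq-1$ and four neighbors in $Z$, so that $e(z)\geq 4$. Hence $w=0$ on $S_{a-2}$, and $e=\Delta u_0$ on $S_{a-3}$. It remains to recall that $a-3>m/20-5$.
\end{proof}

\begin{question}
Pictures of the identity also show four triangles with three grains per site, adjacent to the central square. Can they be obtained from the tropical envelope, as in Proposition~\ref{prop_polynomial}?
\end{question}

\section{Summary}
\label{sec_summary}

We now state the result on the single-source pile in the original coordinates.

\begin{theorem}
\label{th_main}
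For each integer $h\leq 2$ there are positive constants $c,C$ such that the following holds for all sufficiently large $n$. Let $v$ be the toppling function, $s_n$ the final state, and $R$ the radius for the initial state $h+n\delta_0$ on $\ZZ^2$. Let $\Theta$ be the triangle with vertices $(R+1,\pm cR)$ and $(R+1-cR,0)$.
\begin{enumerate}[a)]
\item No site outside $[-R,R]^2$ topples, and every site of the rectangles
$$[-R,R]\times[-cR,cR],\qquad[-cR,cR]\times[-R,R]$$
topples.
\item There is a tropical polynomial $F$, with at most $C$ monomials, such that at all sites of $\Theta$
$$\Big|v(x,y)-\frac{3-h}{2}(R+1-x)(R-x)-F(x,y)\Big|\leq C.$$
\item We have $s_n=3$ at every site of $\Theta$ whose distance to the tropical curve $C(F)$ exceeds $C$. In particular, only $O(R)$ sites of $\Theta$ have fewer than three grains.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $c=c_0/32$ with $c_0$ from Section~\ref{sec_linear}, so that $cR\leq L/4$. Proposition~\ref{prop_column} and Lemma~\ref{lem_monotone} give a). Parts b) and c) follow from Proposition~\ref{prop_polynomial}, where $F$ has at most $(432k+1)^2$ different slopes.
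\end{proof}

By a), every Hausdorff limit of the toppled sets, rescaled by $1/R$, has four segments in its boundary. So it is not a disk, however negative $h$ is.

Finally, let $h=0$. Pegden and Smart \cite{PS1} proved that the functions $z\mapsto s_n(\sqrt n\,z)$, with the argument rounded to the nearest site, converge weakly-$*$ in $L^\infty(\RR^2)$ to a function $s$.

\begin{corollary}
There is $\rho>0$ such that $s=0$ almost everywhere outside $[-\rho,\rho]^2$, and $s=3$ almost everywhere on the triangle with vertices $(\rho,\pm c\rho)$, $(\rho-c\rho,0)$ and on its three rotations. In particular, the support of $s$ has four flat sides and is not a disk.
\end{corollary}

\begin{proof}
The ratio $R_n/\sqrt n$ is bounded away from zero by \eqref{eq_radius}. It is bounded from above by Theorem~\ref{th_main}~c), because $\Theta$ contains at most $n$ grains. Take a subsequence along which $R_n/\sqrt n\to\rho$. The state $s_n$ vanishes outside $[-R_n-1,R_n+1]^2$ and equals $3$ at all but $O(\sqrt n)$ sites of $\Theta$. Passing to the limit, we obtain the claim.
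\end{proof}

\end{document}
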